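\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
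\title[Infinite-dimensional tori for anharmonic crystals]
{Infinite-dimensional invariant tori for Fermi--Pasta--Ulam--Tsingou
lattices and anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study translation-invariant anharmonic crystals on $\Z^d$, $d\ge1$,
among them all analytic Fermi--Pasta--Ulam--Tsingou lattices. We
construct small solutions, almost periodic in space and time, that
superpose infinitely many phonons with rationally independent wave
vectors and frequencies. No disorder, weak coupling, external parameter
or twist condition is used.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In a harmonic crystal, every summable superposition of plane waves, or
phonons, is an almost periodic solution. This paper shows that many
superpositions of infinitely many phonons survive in the anharmonic
crystal
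\begin{equation}\label{eq:crystal}
 \ddot u_x=F\bigl((u_{x+y})_{y\in Y}\bigr),\qquad
 x\in\Z^d,\quad u_x\in\R^r .
\end{equation}
Here $Y=-Y\subset\Z^d$ is finite, and $F$ is real analytic near the
origin and has the inversion symmetry
\begin{equation}\label{eq:symmetry}
 F\bigl((-u_{-y})_{y\in Y}\bigr)=-F\bigl((u_y)_{y\in Y}\bigr).
\end{equation}
The equation is fixed. Our parameters are the wave vectors of the
phonons, which belong to the initial data.

Identical atoms on a Bravais lattice, with analytic pair forces of
finite range, satisfy \eqref{eq:symmetry}. So does the scalar model
\begin{equation}\label{eq:fput}
 \ddot u_x=\sum_{i=1}^d\bigl(V'(u_{x+e_i}-u_x)-V'(u_x-u_{x-e_i})\bigr)
            -W'(u_x),
\end{equation}
where $V,W$ are real analytic, $V''(0)>0$, $W$ is even and $W''(0)\ge0$.
For $W=0$ this is the Fermi--Pasta--Ulam--Tsingou (FPUT) lattice. For
quadratic $V$ it is a Klein--Gordon lattice, such as the $\phi^4$ or the
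Frenkel--Kontorova model.

\subsection{Context and background}

The FPUT problem asks how much of the recurrent motion of a harmonic
lattice is left once anharmonic forces are present. For a periodic chain
with a fixed number of particles, KAM theory applies, by the normal form
results of Rink~\cite{Rink} and of Henrici and Kappeler~\cite{HK}. The
admissible amplitude depends on the number of particles, however, and
these theorems do not pass to the limit of infinitely many degrees of
freedom; see the survey~\cite{BCM}.

On the infinite chain, a single phonon continues to a periodic
travelling wave~\cite{FV,Iooss}. With several incommensurate phonons one
meets small divisors. Multiphase waves were studied by Deift,
Kriecherbauer and Venakides~\cite{DKV} in connection with periodically
driven chains. Kriecherbauer~\cite{Kr} constructed such waves, with
finitely many phases, by the method of Craig, Wayne and
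Bourgain~\cite{CW,B05}. For nonlinear Schr\"odinger equations on the
whole space, Wang~\cite{W1,W2} obtained spatially quasi-periodic
solutions with the wave vectors as parameters.

The integrable Toda chain also has solutions with infinitely many
phases~\cite{BDLV}. It is natural to ask whether this requires
integrability. The results above do not answer the question, because
their smallness conditions depend on the number of phases.

\subsection{Statement of the main result}

The dynamical matrix of \eqref{eq:crystal} is
\[
 \cD(q)=-\sum_{y\in Y}\partial_{u_y}F(0)\,e^{iq\cdot y},\qquad q\in\R^d .
\]
It is real by \eqref{eq:symmetry}. A \emph{phonon branch} consists of a
bounded connected open set $\cO\subset\R^d$ and real analytic maps
$\Omega:\cO\to(0,\infty)$, $v:\cO\to\R^r$, such that $\Omega(q)^2$ is an
algebraically simple eigenvalue of $\cD(q)$, and $v(q)$ is an
eigenvector with first component $1$. We call the branch
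\emph{admissible} if $\Omega$ is not affine and
\begin{equation}\label{eq:harmonics}
 \det\bigl(p^2\Omega(q)^2-\cD(pq)\bigr)\not\equiv0\ \text{ on }\cO
 \qquad\text{for every integer }p\ge2 .
\end{equation}
We write $\mu$ for the normalized Lebesgue measure on each power
$\cO^n$, and $|\cdot|$ for the supremum norm of a vector. For functions
on $\T^n$ or $\T^{\N}$, where $\T=\R/2\pi\Z$, put
\[
 \|z\|_\gamma=\sum_{\ell}|\hat z(\ell)|\,e^{\gamma|\ell|^{1/2}},
\]
the sum being over finitely supported integer vectors. For a sequence of
wave vectors $K=(K_j)$, let $Kx=(K_j\cdot x)_j$.

\begin{theorem}\label{thm:main}
Let $(\cO,\Omega,v)$ be an admissible branch and let $0<\varepsilon<1$.
There are amplitudes $a_j>0$ with $\sum_ja_j\le\varepsilon$, and a
compact set $\cK\subset\cO^{\N}$ whose projection to $\cO^n$ has
$\mu$-measure at least $(1-\varepsilon)^n$ for every $n$, with the
following property. For each $K\in\cK$ there are frequencies $\omega_j$
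and odd functions $z_j:\T^j\to\R^r$ with
\[
 |\omega_j-\Omega(K_j)|\le\varepsilon,\qquad
 \|z_j-v(K_j)\sin\theta_j\|_1\le\varepsilon\qquad(j\ge1),
\]
such that $U(\theta)=\sum_ja_jz_j(\theta_1,\dots,\theta_j)$ satisfies
the assertions below.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\theta\in\T^{\N}$,
\[
 u_x(t)=U(\theta+Kx-\omega t)
\]
solves \eqref{eq:crystal} for all $t\in\R$. It is Bohr almost periodic
on $\Z^d\times\R$.
\item The map $\theta\mapsto(u(0),\dot u(0))$ is a homeomorphism of
$\T^{\N}$ onto an invariant subset of
$\ell^\infty(\Z^d;\R^r)^2$.
\item The frequencies $\omega_j$ are rationally independent, and so are
$2\pi$ and the coordinates of all the $K_j$. In particular, every orbit
on this torus is dense in it, and none is quasi-periodic in time.
\end{enumerate}
\end{theorem}

\begin{remark}
The amplitudes are chosen one after another, and we give no rate for
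their decay. We do not claim that $\cK$ has positive product measure, or
that the tori are stable. The solutions are bounded and do not decay in
space. The proof also produces, for every $n$, quasi-periodic solutions
with $n$ phonons for a set of wave vectors of measure at least
$(1-\varepsilon)^n$.
\end{remark}

\begin{corollary}\label{cor:fput}
Theorem~\ref{thm:main} applies to every lattice \eqref{eq:fput}, in every
dimension, with $\cO=(0,2\pi)^d$.
\end{corollary}
\begin{proof}
Here $r=1$, $v=1$ and
$\Omega(q)^2=\cD(q)=W''(0)+4V''(0)\sum_i\sin^2(q_i/2)$. This function
$\Omega$ is not affine. Since $|\sin pt|<p|\sin t|$ for $0<t<\pi$ and
$p\ge2$, we have $\cD(pq)<p^2\Omega(q)^2$ on $\cO$.
\end{proof}

\subsection{Historical remarks on almost periodic lattice motions}

Infinite-dimensional tori for lattices go back to Fr\"ohlich, Spencer
and Wayne~\cite{FSW} and to P\"oschel~\cite{P90}, where the frequencies
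of the individual sites serve as parameters. Chierchia and
Perfetti~\cite{CP} treated coupled rotators with rapidly growing
frequencies. Fontich, de la Llave and Sire~\cite{FLS} allowed
translation-invariant systems; in their solutions most sites stay near a
hyperbolic equilibrium. Recently, Dolgopyat, Fayad and
Paradela~\cite{DFP} constructed full-dimensional tori for weakly
interacting particles with long-range forces.

These works perturb uncoupled oscillators, and each frequency is
attached to a region of space. In a crystal the harmonic coupling is of
order one and the unperturbed modes are extended. To our knowledge, no
infinite-dimensional torus has been constructed in this setting for a
nonintegrable lattice. Table~\ref{tab} places our result.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|c|c|c|}
\hline
unperturbed system & one frequency & finitely many & infinitely many\\
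\hline
uncoupled oscillators & \cite{MA} & \cite{FLS} & \cite{FSW,P90,CP,FLS,DFP}\\
\hline
harmonic crystal & \cite{FV,Iooss} & \cite{Rink,HK,Kr} & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Some recurrent motions of nonintegrable lattices.}
\label{tab}
\end{table}

We add one mode at a time, each much smaller than its predecessors.
This scheme of successive openings is due to P\"oschel~\cite{P02}.
Bernier, Gr\'ebert and Robert~\cite{BGR} carried it out without external
parameters for nonlinear Schr\"odinger equations on the circle, using
the amplitudes as parameters and a normal form around each torus.

\subsection{Main difficulties and proof strategy}

The linear spectrum of a crystal is continuous, so we have no normal
form around a finite-dimensional torus from which to read off the next
mode. We replace it by three pieces of information that can be handed
from one stage to the next.

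The first is a \emph{spare phonon}: together with the wave, we construct
a solution of the linearized equation with one more free wave vector.
Two copies of it, at different wave vectors, do not interact. We give
one copy a small amplitude and keep the other as the new spare.

The second is a large deviation estimate for the Green's functions of
the linearized operator, uniform in the Bloch wave vector. At zero
amplitude the new operator is a direct sum of translates of the old one,
so it inherits this estimate at all scales. The multiscale analysis can
therefore be restarted at an arbitrarily large scale, and nothing further
is required of the earlier amplitudes.

The third is a transversality property of the map from wave vectors to
frequencies. It takes the place of the twist condition. It survives the
duplication because the two copies have different group velocities.

Within a stage we use a Newton scheme of Craig--Wayne--Bourgain type.
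The use of Cartan's estimate comes from Bourgain, Goldstein and
Schlag~\cite{BGS}. The elimination of multiple resonances by
semialgebraic geometry, which leaves resonance-free annuli, is due to
Bourgain~\cite{B07}. Our shifts depend nonlinearly on the parameters, and
we prove the versions that we need.

Section~\ref{sec:setting} sets up the equations and the inductive
hypotheses. Sections~\ref{sec:green} and~\ref{sec:measure} contain the
Green's function and measure estimates. Section~\ref{sec:newton} opens
one mode, Section~\ref{sec:openings} duplicates the spare phonon and
iterates, and Section~\ref{sec:limit} proves Theorem~\ref{thm:main}.

\section{Functional setting}\label{sec:setting}

Fix $n\ge0$ and put $\nu=n+1$. The first $n$ phonons have amplitudes
$a_1,\dots,a_{n-1}>0$ and $a_n\ge0$, with $\sum a_j<1$. The last phonon
is the spare. Balls are closed and taken in the supremum norm, and $|E|$
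is the Lebesgue measure of a set $E$. Constants $C$, and the meaning of
``$m$ large'', may depend on $F$, $\nu$, $a_1,\dots,a_{n-1}$ and the
other fixed data of a stage. They never depend on $a_n$ or on the scale.

\subsection{Scales and spaces}

Put $L_m=2^m$ and $\Lambda_m=[-L_m,L_m]^\nu\cap\Z^\nu$, and let $\Pi_m$
be the Fourier projection on $\Lambda_m$. Set
\[
 \gamma_m=1+\frac1m,\qquad \tau_m=\exp(-L_m^{1/3}),\qquad
 E_m=\exp\bigl(2^{m^{2/3}}\bigr),\qquad
 \rho_m=\exp\bigl(-2^{m^{3/4}}\bigr).
\]
For each fixed $C$, the quantities $L_m^C/E_m$,
$E_m^C\rho_m/\rho_{m-1}$ and $\tau_m\rho_m^{-C}$ tend to zero faster than
any power of $L_m^{-1}$. Also $\sum_{j>m}\tau_j\le\tau_m$ for large $m$.

Choose $\varrho>0$ so that the Taylor series of $F$ converges absolutely
on the polydisc of radius $4\varrho$. For $K=(K_1,\dots,K_\nu)$, define
\[
 \cN(U)=F\bigl((U(\cdot+Ky))_{y\in Y}\bigr),\qquad
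 c_y=\partial_{u_y}F\bigl((U(\cdot+Ky'))_{y'\in Y}\bigr).
\]
By \eqref{eq:symmetry}, $\cN$ maps odd functions to odd functions. The
norms $\|\cdot\|_\gamma$ are submultiplicative. Translation by $Ky$ is an
isometry for real $K$. It has norm at most $2$ on the range of $\Pi_m$ if
$|\operatorname{Im}K|\le\rho_{m-1}$ and $m$ is large. In both cases
$\cN(U)$, $c_y$ and their derivatives in $U$ of any fixed order are
bounded in $\|\cdot\|_\gamma$ for $\|U\|_\gamma\le3\varrho/2$. On the
range of $\Pi_m$, a derivative in $K$ costs a factor $CL_m$.

\subsection{The rescaled equation}

Write $D=-i\partial_\theta$. The function $U(\theta+Kx-\omega t)$ solves
\eqref{eq:crystal} if
\begin{equation}\label{eq:hull}
 (\omega\cdot D)^2U+\cN(U)=0 .
\end{equation}
Let $P_j$ be the projection on the modes $\ell\in\Z^\nu$ whose last
nonzero entry is $\ell_j$. Our unknown is $X=(z,\omega)$, where
$\omega\in\mathbb C^\nu$ and $z:\T^\nu\to\mathbb C^r$ is odd. We require
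the first component of each $\hat z(e_j)$ to be $1/(2i)$. Set
\[
 z_j=P_jz,\qquad U=\sum_{j\le n}a_jz_j,\qquad
 \|X\|_\gamma=\max_j\max\bigl(\|z_j\|_\gamma,|\omega_j|\bigr).
\]
We call $(z_j,\omega_j)$ the $j$th component of $X$, and we call $X$ real
if $z$ and $\omega$ are real. The equation to be solved is
\begin{equation}\label{eq:Phi}
 \Phi(X):=(\omega\cdot D)^2z+\sum_{j\le n}a_j^{-1}P_j\cN(U)
           +\cN'(U)z_\nu=0 .
\end{equation}
Its first $n$ components are equivalent to \eqref{eq:hull} if $a_n>0$.
They form a closed system that involves neither $(z_\nu,\omega_\nu)$ nor
$K_\nu$. The last component is the linearized equation. Since
\[
 a_n^{-1}P_n\cN(U)=P_n\int_0^1\cN'(U-sa_nz_n)z_n\,ds,
\]
the map $\Phi$ is analytic in $a_n$, including at $a_n=0$.

For $\xi\in\R^\nu$, write $\xi K=\sum_j\xi_jK_j$ and
$A\xi=(\xi K,\omega\cdot\xi)$. For $\zeta=(q,\sigma)\in\R^d\times\R$,
consider the matrix on $\Z^\nu$ with $r\times r$ entries
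\begin{equation}\label{eq:H}
 H(\zeta)(\ell,\ell')=(\sigma+\omega\cdot\ell)^2\delta_{\ell\ell'}
   +\sum_{y\in Y}\hat c_y(\ell-\ell')\,e^{i(q+\ell'K)\cdot y}.
\end{equation}
It is $2\pi$-periodic in $q$, and $H(0)=(\omega\cdot D)^2+\cN'(U)$.
Translating both indices by $\ell$ replaces $\zeta$ by $\zeta+A\ell$.
Define
\[
 J_m(X)(h,\beta)=\Pi_m\Bigl(H(0)h+\sum_{j\le\nu}\beta_jb_j\Bigr),\qquad
 b_j=2(\omega\cdot D)D_j
 \begin{cases}U/a_j,&j<n,\\ z_j,&j\ge n.\end{cases}
\]
Here $\beta\in\mathbb C^\nu$, and $h=\Pi_mh$ is odd, with the first
component of each $\hat h(e_j)$ equal to zero. The values of $J_m(X)$ are
odd functions in the range of $\Pi_m$, so it is a square matrix. We
measure it either in $\|\cdot\|_\gamma$ or in the supremum norm of the
Fourier coefficients and of $\beta$.

\begin{lemma}[The differential]\label{lem:differential}
Let $z=\Pi_mz$, $\|X\|_\gamma\le C$, $\|U\|_\gamma\le\varrho$ and
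$|\operatorname{Im}K|\le\rho_m$. If $\|J_m(X)^{-1}\|_\gamma\le E$, where
$E\ge1$, then the differential of $\Pi_m\Phi$ at $X$ has an inverse of
norm at most $L_m^CE^3$.
\end{lemma}
\begin{proof}
Since $U$ does not depend on $\theta_\nu$, we have $J_m=J'\oplus J''$,
where $J'$ acts on the first $n$ components. Suppose that $a_n>0$, and
let $\mathbf a$ multiply the $j$th component by $a_j$. The differential
is block triangular. Its diagonal blocks are $\mathbf a^{-1}J'\mathbf a$
and $J''$, and the remaining block has norm at most $L_m^C$.

In $\mathbf a^{-1}J'^{-1}\mathbf a$, a factor $a_n^{-1}$ occurs only in
the blocks from the components $j<n$ to the component $n$. Let $P$ be the
projection on the $n$th component. We have
$[P_n,H(0)]=O(a_n)$, $P_nb_j=O(a_nL_m^C)$ for $j<n$, and $P_nb_n=b_n$.
Hence $\|[P,J']\|\le a_nL_m^C$, and
\[
 \|[P,J'^{-1}]\|=\|J'^{-1}[P,J']J'^{-1}\|\le a_nL_m^CE^2 .
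\]
This bounds those blocks uniformly in $a_n$. The case $a_n=0$ follows by
letting $a_n\downarrow0$ with $X$ fixed.
\end{proof}

\subsection{Regular families}

Fix $\mathbf e\in\R^d$ with $\partial_{\mathbf e}^2\Omega\not\equiv0$.
Given a frequency map $\omega(K)$, let $s(K,\xi)\ge0$ be the radius of
the largest ball around $0\in\R^{d+1}$ contained in the image of the unit
ball under the differential of $K\mapsto A\xi$. We say that $\omega$ is
\emph{$\alpha$-transversal} at $K$ if
\begin{equation}\label{eq:transversal}
 |\omega(K)\cdot\xi|+s(K,\xi)\ge\alpha\qquad\text{for all }|\xi|=1 .
\end{equation}
For $M=L_k$, a point $\zeta$ is \emph{$(k,\lambda)$-good} if the
restriction of $H(\zeta)$ to $\Lambda_k$ is invertible and
\begin{equation}\label{eq:good}
 |H_{\Lambda_k}(\zeta)^{-1}(\ell,\ell')|
 <\lambda\exp\bigl(M^{1/4}-\tfrac12|\ell-\ell'|^{1/2}\bigr)
 \qquad(\ell,\ell'\in\Lambda_k).
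\end{equation}

\begin{definition}\label{def:family}
A \emph{regular family of order $n$} consists of a compact set
$G\subset\cO^\nu$ of positive measure, a large integer $m_0$, a number
$0<c<1$, and maps $X^m=(z^m,\omega^m)$, $m\ge m_0$, with $z^m=\Pi_mz^m$.
The map $X^m$ is real for real $K$ and holomorphic near
\[
 O_m=\{K\in\mathbb C^{d\nu}:\dist(K,G)\le\rho_m\},
\]
and the following conditions hold.
\begin{enumerate}[label=(R\arabic*)]
\item On $O_m$, $\Pi_m\Phi(X^m)=0$, and the first $n$ components of $X^m$
are functions of $K_1,\dots,K_n$ only.
\item On $O_m$, $\|U^m\|_{\gamma_m}<(1-1/m)\varrho$, and
$\|X^m-X^{m-1}\|_{\gamma_m}<\tau_m$ if $m>m_0$.
\item On $O_m$, $\|J_m(X^m)^{-1}\|<E_m$ in the supremum norm.
\item For $K\in G$ and $q\in\R^d$, the set of $\sigma\in\R$ such that
$(q,\sigma)$ is not $(m,1)$-good for $X^m(K)$ has measure less than
$\exp(-L_m^c)$.
\item For some $\alpha>0$, the limit $\omega^\infty$ of $\omega^m$ is
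$\alpha$-transversal on $G$, and
$|(\mathbf e\cdot\partial_{K_\nu})^2\omega^\infty_\nu|\ge\alpha$ on $G$.
\end{enumerate}
\end{definition}

By (R2), $X^m$ converges uniformly on $G$, in $\|\cdot\|_1$, to a
solution $X^\infty$ of \eqref{eq:Phi}. The derivatives in (R5) are the
limits of those of $\omega^m$. More precisely, take real cutoffs $\chi_m$
equal to $1$ within distance $\rho_m/4$ of $G$, supported within distance
$\rho_m/2$, and with $C^2$ norm at most $C\rho_m^{-2}$. By Cauchy's
estimates,
\begin{equation}\label{eq:C2}
 \|\chi_m(\omega^m-\omega^{m-1})\|_{C^2}\le C\rho_m^{-2}\tau_m .
\end{equation}
Summing these increments gives functions on $\R^{d\nu}$ that agree with
$\omega^m$ within distance $\rho_m/4$ of $G$ and converge in $C^2$.

Cauchy's estimates also give the following. Let $K\in G$,
$|K'-K|\le\rho_m$, $z=\Pi_mz$ and
$\|X-X^{m-1}(K')\|_{\gamma_m}\le\tau_m$. Then, for large $m$,
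\begin{equation}\label{eq:frozen}
 \|J_m(X;K')-J_m(X^{m-1}(K);K)\|
 \le L_m^C\Bigl(\frac{\rho_m}{\rho_{m-1}}+\tau_m\Bigr)\le E_m^{-2},
\end{equation}
both in $\|\cdot\|_{\gamma_m}$ and in the supremum norm. A family stays
regular if we increase $m_0$, decrease $c$, or pass to a compact subset
of $G$ of positive measure.

\section{Green's function estimates}\label{sec:green}

In this section $X$ and $K$ are real, with $\|X\|_{\gamma'}\le C$ and
$\|U\|_{\gamma'}\le3\varrho/2$ for some $\gamma'\in[1,2]$. The letters
$x,y,w$ denote points of $\Z^\nu$, and $\|\cdot\|$ is the supremum norm
or the corresponding operator norm. For real $\zeta$,
\begin{equation}\label{eq:offdiag}
 \sum_{w\ne y}|H(\zeta)(y,w)|\,e^{\gamma'|y-w|^{1/2}}\le C .
\end{equation}

\subsection{Local estimates}

\begin{lemma}[Stability of good points]\label{lem:stable}
Let $M=L_k$ be large and $1\le\lambda\le9$. Every $\zeta$ with
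$|\sigma|\ge M^2$ is $(k,1)$-good. If $\zeta$ is $(k,\lambda)$-good for
$X$ and
\[
 \|X-X'\|_1+|\zeta-\zeta'|\le\exp(-3M^{1/4}),
\]
then $\zeta'$ is $(k,\lambda+1)$-good for $X'$. Likewise, for any matrix
on $\Lambda_k$, changing the entries by at most $e^{-M}$ changes
$\lambda$ in \eqref{eq:good} to at most $\lambda+1$.
\end{lemma}
\begin{proof}
For $|\sigma|\ge M^2$ the diagonal dominates, and we use
\eqref{eq:offdiag}. In the remaining cases, the entry $(x,y)$ changes by
at most $\exp(-2M^{1/4}-\frac12|x-y|^{1/2})$. Since $|\cdot|^{1/2}$ is
subadditive, the Neumann series converges with ratio at most
$CM^{2\nu}e^{-M^{1/4}}$.
\end{proof}

The next notion is a variant of the good sites of Berti and
Bolle~\cite{BB}. For a finite set $\Lambda$, a site $x\in\Lambda$ is
\emph{$R$-controlled} for $H_\Lambda$ if every
$h:\Lambda\to\mathbb C^r$ satisfies
\[
 |h(x)|\le\tfrac1{10}\|h\|+e^R\max_{|y-x|\le R}|H_\Lambda h(y)| .
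\]
This property persists when $R$ is increased. If all sites have it, then
$\|H_\Lambda^{-1}\|\le2e^R$.

Let $\Lambda$ be a box with sides at least $2M$, where $M=L_k$ is large.
For $x\in\Lambda$, let $x^*$ be the point, nearest to $x$ in each
coordinate, for which $x^*+\Lambda_k\subset\Lambda$. Then
$|x-x^*|\le M$, and the rest of $\Lambda$ is at distance more than $M$
from $x$. Suppose that $\zeta+Ax^*$ is $(k,10)$-good. Let $g_x$ be the
row $x$ of $H_{x^*+\Lambda_k}(\zeta)^{-1}$, extended by zero. By
\eqref{eq:good} and \eqref{eq:offdiag},
\begin{equation}\label{eq:row}
 \|g_x\|\le e^{2M^{1/4}},\qquad
 \|g_xH_\Lambda(\zeta)-\delta_x\|
   \le CM^\nu e^{M^{1/4}-M^{1/2}/2}\le\tfrac1{20}.
\end{equation}
In particular, $x$ is $2M$-controlled for $H_\Lambda(\zeta)$.

\begin{lemma}[Weighted estimate]\label{lem:weight}
Let $R$ be large, $0<\gamma\le\gamma'-R^{-1/4}$, and
$\varphi=\gamma t^{1/2}$, where $t:\Lambda\to[R^6,\infty)$ is
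$1$-Lipschitz. If $x$ is $R$-controlled, then
\[
 e^{\varphi(x)}|h(x)|\le\tfrac12\|e^\varphi h\|
   +e^{R+1}\max_{|y-x|\le R}e^{\varphi(y)}|H_\Lambda h(y)| .
\]
\end{lemma}
\begin{proof}
We have $|\varphi(y)-\varphi(w)|\le\gamma|y-w|^{1/2}$, and
$|\varphi(y)-\varphi(w)|\le1$ if $|y-w|\le R^3$. Apply the definition to
the restriction $h'$ of $h$ to the ball of radius $R^3$ around $x$, and
multiply by $e^{\varphi(x)}$. The first term is at most
$\frac e{10}\|e^\varphi h\|$. For $|y-x|\le R$, \eqref{eq:offdiag} gives
\[
 e^{\varphi(x)}|H_\Lambda(h-h')(y)|
 \le C\exp\bigl(-R^{-1/4}(R^3-R)^{1/2}\bigr)\|e^\varphi h\|
 \le\tfrac1{10}e^{-R}\|e^\varphi h\| .\qedhere
\]
\end{proof}

\subsection{The multiscale step}

For $L=L_m$, define
\begin{equation}\label{eq:annuli}
 S_1=L^\kappa,\qquad T_i=S_i^{4\nu+16},\qquad
 S_{i+1}=T_i^{4(d+1)(\nu+d)},
\end{equation}
where $\kappa=\kappa(\nu,d)>0$ is determined by $T_{d+1}=L^{1/20}$.

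We use Cartan's estimate in the following
form~\cite[Lecture~11]{Levin}. If $f$ is holomorphic on
$|\sigma-\sigma_1|\le\rho$, with $f(\sigma_1)=1$ and $\log|f|\le\Theta$,
then
\begin{equation}\label{eq:cartan}
 \bigl|\{\sigma\in\R:|\sigma-\sigma_1|\le\rho/10,\
     \log|f(\sigma)|<-t\Theta\}\bigr|\le C\rho e^{-t/C}\qquad(t>0).
\end{equation}

\begin{proposition}[Large deviations]\label{prop:msa}
Let $m$ be large, and let $M=L_k$ and $M'=L_{k'}$ satisfy
$m^{20}\le M\le M'\le m^C$. Assume the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $q$, the set of $\sigma$ such that $(q,\sigma)$ is not
$(k',2)$-good has measure at most $e^{-2M}$.
\item If $\zeta$ is not $(k,4)$-good, there is $i\le d+1$ such that
$\zeta+A\ell$ is $(k,4)$-good for all $S_i\le|\ell|\le T_i$.
\end{enumerate}
Then, for each $q$, the set of $\sigma$ such that $(q,\sigma)$ is not
$(m,1)$-good has measure less than $\exp(-L^{\kappa/2})$.
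\end{proposition}
\begin{proof}
Fix $q$ and omit it from the notation. Cover $[-L^2,L^2]$ by adjacent
intervals $I$ of length $e^{-M}/10$. Fix such an interval, with centre
$\sigma_0$, and a site $x\in\Lambda_m$. We claim that $x$ is
$T_{d+1}$-controlled for $H_{\Lambda_m}(\sigma)$ for all $\sigma\in I$
outside a set of measure $e^{-S_1}|I|$.

If $(q,\sigma_0)+Ax^*$ is $(k,4)$-good, this follows from
Lemma~\ref{lem:stable} and \eqref{eq:row}. Otherwise, take $S=S_i$ and
$T=T_i$ from (b), and set
\[
 Q=\{y\in\Lambda_m:|y-x|\le T/2\},\qquad Q_0=\{y\in Q:|y-x|\le2S\}.
\]
For $y\in Q\setminus Q_0$ we have $S\le|y^*-x^*|\le T$, whether $y^*$ is
formed in the box $Q$ or in $\Lambda_m$.

\step{1. The inverse on $Q$.}
By (a) and $CL^\nu e^{-2M}<|I|$, there is $\sigma_1\in I$ such that
$(q,\sigma_1)+Ay$ is $(k',2)$-good for all $y\in Q$. Hence
$\|H_Q(\sigma_1)^{-1}\|\le2e^{2M'}$. Define a square matrix $g$ on $Q$ as
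follows. For $y\in Q_0$, its row is that of $H_Q(\sigma_1)^{-1}$. For
$y\notin Q_0$, it is the row $g_y$ of \eqref{eq:row}, for the box $Q$ and
the point $\sigma_0$.

For complex $\sigma$ with $|\sigma-\sigma_1|\le e^{-M}$, the matrix
$H_Q(\sigma)$ varies by at most $CL^2e^{-M}$. Thus the rows of
$gH_Q(\sigma)-\mathrm{Id}$ have norm at most $1/10$ outside $Q_0$, and at
most $e^{2M'}$ in $Q_0$. The Schur complement $\Sigma(\sigma)$ of
$gH_Q(\sigma)$ on $Q_0$ is therefore holomorphic, with
\[
 \|\Sigma\|\le Ce^{2M'},\qquad \Sigma(\sigma_1)=\mathrm{Id},\qquad
 \log|\det\Sigma|\le CM'S^\nu\le S^{\nu+1}.
\]
Apply \eqref{eq:cartan} with $t=S^2$. Outside a subset of $I$ of measure
$e^{-S_1}|I|$, we get $|\det\Sigma|\ge\exp(-S^{\nu+3})$. For such
$\sigma$, Cramer's rule and $H_Q^{-1}=(gH_Q)^{-1}g$ give
\begin{equation}\label{eq:Qinverse}
 \|H_Q(\sigma)^{-1}\|\le\exp(S^{\nu+4})=\exp(T^{1/4}).
\end{equation}

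\step{2. Control of the site $x$.}
Fix such a $\sigma$ and write $H=H_{\Lambda_m}(\sigma)$. Given $h$, let
$f_0=\max_{|y-x|\le T}|Hh(y)|$. All sites of
$\mathcal A=Q\setminus Q_0$ are $R$-controlled, with $R=2M$. Use
Lemma~\ref{lem:weight} with $\gamma=1/2$ and
$t=\max(R^6,\dist(\cdot,\Lambda_m\setminus\mathcal A))$. It yields
\[
 \|e^\varphi h\|\le e^{R^3}\|h\|+e^{2\sqrt T}f_0 .
\]
On the shell $T/8\le|w-x|\le3T/8$ we have $\varphi\ge\sqrt T/6$, so there
\[
 |h(w)|\le e^{-\sqrt T/7}\|h\|+e^{2\sqrt T}f_0 .
\]
Let $\chi$ be the indicator of $|y-x|\le T/4$. If the entry $(y,w)$ of
$[H,\chi]$ is nonzero, then $w$ lies in the shell or $|y-w|\ge T/8$. On
$Q$ we have $H_Q\chi h=\chi Hh+[H,\chi]h$. By \eqref{eq:offdiag} and
\eqref{eq:Qinverse},
\[
 |h(x)|\le Ce^{T^{1/4}}\bigl(e^{-\sqrt T/7}\|h\|+e^{2\sqrt T}f_0\bigr).
\]
Thus $x$ is $T$-controlled, which proves the claim.

\step{3. Decay.}
For $|\sigma|\le L^2$ outside a set of measure $CL^{\nu+2}e^{-S_1}$, every
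site is $R$-controlled with $R=L^{1/20}$. Apply Lemma~\ref{lem:weight} to
the column $y$ of $H^{-1}$, with $\gamma=1/2$ and
$t=\max(R^6,|\cdot-y|)$. We obtain
\[
 |H^{-1}(x,y)|\le2e^{R+1+R^3/2}e^{-|x-y|^{1/2}/2},
\]
which implies \eqref{eq:good} at scale $L$ with $\lambda=1$. Larger
$|\sigma|$ are covered by Lemma~\ref{lem:stable}.
\end{proof}

\section{Measure estimates}\label{sec:measure}

\subsection{Semialgebraic sets}

A semialgebraic set has \emph{complexity} at most $B\ge2$ if it is a
Boolean combination of at most $B$ polynomial inequalities of degree at
most $B$. The complexity of a map is that of its graph. We use the
following facts, in which the number of variables is fixed.
\begin{enumerate}[label=(S\arabic*)]
\item A set defined from sets of complexity $B$ by a first-order formula
of bounded length has complexity at most $B^C$. A family of nonempty sets
of complexity $B$ has a selection of complexity at most $B^C$.
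\item The domain of a function of one variable of complexity $B$ is a
union of at most $B^C$ points and open intervals, on each of which the
function is $C^1$ and monotone.
\item Let $\cS\subset\R^N$ have complexity $B$ and contain no ball of
radius $\eta$. Then its $\eta$-neighbourhood meets any ball of radius
$s\ge\eta$ in measure at most $B^C\eta s^{N-1}$.
\end{enumerate}
Facts (S1) and (S2) follow from cylindrical
decomposition~\cite[Chapters~5 and~11]{BPR}. In (S3), $\cS$ lies within
distance $\eta$ of its boundary, hence of a hypersurface of degree at most
$B^2$. The bound is then Wongkew's theorem on tubular
neighbourhoods~\cite{Wongkew}.

\subsection{Elimination of resonances}

Let $I\subset\R^{d\nu}$ be a cube contained in a fixed bounded set. Let
$\omega:I\to\R^\nu$ be a polynomial map of degree at most $B$, with
$\|\omega\|_{C^2}\le C_0$, which is $\alpha$-transversal on $I$. Constants
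below may depend on $\alpha$ and $C_0$. Put
$Z=[-\pi,\pi]^d\times[-B,B]$. For a subset $\cS_K$ of $Z$, we write
$\zeta\mathbin{\dot\in}\cS_K$ if some translate of $\zeta$ by
$2\pi\Z^d\times\{0\}$ belongs to $\cS_K$. The same notation is used in
powers of $Z$.

The next lemma is a version of Bourgain's steep plane
lemma~\cite[Chapter~9]{B05} for nonlinear shifts. Its first step adapts
the selection argument of Kurdyka~\cite{Kurdyka}.

\begin{lemma}[One resonance]\label{lem:one}
Let $\cS\subset I\times Z$ have complexity at most $B$, and let
$B^{C_1}\le S\le T$, with $C_1$ a sufficiently large constant. Consider
the set of $K\in I$ such that the fibre $\cS_K$ contains no ball of
radius $\delta$, and $A(K)\ell\mathbin{\dot\in}\cS_K$ for some
$\ell\in\Z^\nu$ with $S\le|\ell|\le T$. Its measure is at most
\[
 B^C\bigl(S^{-1/2}+T^{\nu+d}\delta\bigr).
\]
\end{lemma}
\begin{proof}
We may assume that $T\delta\le1$. Delete the fibres that contain a ball
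of radius $\delta$, and set
$\psi(K,\zeta)=\min(1,\dist(\zeta,\cS_K))$. This function has complexity
at most $B^C$ and is $1$-Lipschitz in $\zeta$.

\step{1. Most fibres move slowly.}
For a coordinate vector $e_i$ of $\R^{d\nu}$, let $\mathcal E_i$ be the
set of $K$ for which some $\zeta\in Z$ satisfies
\[
 \limsup_{t\to0}|t|^{-1}|\psi(K+te_i,\zeta)-\psi(K,\zeta)|>S^{1/2}.
\]
Let $K(t)$ be a line parallel to $e_i$. For $K(t)\in\mathcal E_i$, select
such a point $\zeta(t)$ by (S1), and put $f(t)=\psi(K(t),\zeta(t))$.
Wherever $f$ and $\zeta$ are differentiable, we have
$|f'|+|\zeta'|>S^{1/2}$. By (S2), the integral of the left side is at most
$B^C$. Fubini's theorem shows that $\mathcal E=\bigcup_i\mathcal E_i$ has
measure at most $B^CS^{-1/2}$.

\step{2. The shifts move quickly.}
For $S\le|\ell|\le T$ and $j\in\Z^d$, put $f(K)=A(K)\ell-(2\pi j,0)$ and
\[
 \mathcal R=\{K\in I\setminus\mathcal E:f(K)\in\cS_K\}.
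\]
This set has complexity at most $B^C$. Suppose that it contains the ball
of radius $\delta$ around some $K_0$. Then
$|\omega(K_0)\cdot\ell|\le B\le\alpha|\ell|/2$. By
\eqref{eq:transversal}, the $C^2$ bound and the inverse function theorem,
the image of this ball under $f$ contains a ball of radius
$s=\alpha|\ell|\delta/4$.

On the other hand, the ball around $K_0$ avoids $\mathcal E$, so
$\psi(\cdot,\zeta)$ is $d\nu S^{1/2}$-Lipschitz on it for every
$\zeta\in Z$. Its image therefore lies within distance
$\eta=d\nu S^{1/2}\delta$ of the single fibre $\cS_{K_0}$. Now (S3) gives
$s\le B^C\eta$, so that $S^{1/2}\le B^C$. This is false if $C_1$ is large.

Hence $\mathcal R$ contains no ball of radius $\delta$, and
$|\mathcal R|\le B^C\delta$ by (S3). At most $CT^{\nu+d}$ pairs
$(\ell,j)$ give a nonempty set.
\end{proof}

\begin{lemma}[Several resonances]\label{lem:several}
Let $p\le d+1$, let $\cS\subset I\times Z^p$ have complexity at most $B$,
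and let $B^{C_2}\le S_i\le T_i$, with $C_2$ a sufficiently large constant.
Let $0<\delta<1$. Consider the set of $K\in I$ such that
$|\cS_K|\le\delta$ and
$(A\ell_1,\dots,A\ell_p)\mathbin{\dot\in}\cS_K$ for some
$S_i\le|\ell_i|\le T_i$. Its measure is at most
\begin{equation}\label{eq:several}
 B^C\Bigl(\sum_{i\le p}(T_1\cdots T_{i-1})^{\nu+d}S_i^{-1/2}
      +(T_1\cdots T_p)^{\nu+d}\delta^{1/C}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
For $p=1$, such a fibre contains no ball of radius $\delta^{1/(d+1)}$, and
Lemma~\ref{lem:one} applies. For $p>1$, put $N=(p-1)(d+1)$ and
$\eta=\delta^{1/(2N)}$. Let $\cS'$ be the set of $(K,\zeta_1)$ over which
the section of $\cS$ contains a ball of radius $\eta$. If
$|\cS_K|\le\delta$, then $|\cS'_K|\le\delta^{1/2}$. The case $p=1$ bounds
the measure of those $K$ for which some
$A\ell_1\mathbin{\dot\in}\cS'_K$.

For the other $K$, the section of $\cS_K$ over each point
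$A(K)\ell_1-(2\pi j,0)$ has measure at most $B^C\eta$, by (S3). For fixed
$(\ell_1,j)$, these sections form a subset of $I\times Z^{p-1}$ of
complexity at most $B^C$. Apply the inductive hypothesis to each of these
$CT_1^{\nu+d}$ sets.
\end{proof}

\begin{corollary}[Resonance-free annuli]\label{cor:annuli}
Let $\cB\subset I\times[-\pi,\pi]^d\times[-B/2,B/2]$ have complexity at
most $B$, and let $p=d+1$. After enlarging the constants,
\eqref{eq:several} also bounds the measure of the set of $K$ for which
$|\cB_K|\le\delta$ and there are $\zeta$ and $S_i\le|\ell_i|\le T_i$ with
\[
 \zeta,\ \zeta+A\ell_1,\ \dots,\ \zeta+A\ell_{d+1}\mathbin{\dot\in}\cB_K .
\]
\end{corollary}
\begin{proof}
Let $\cS_K$ consist of the $(\zeta_i)\in Z^{d+1}$ for which some
$\zeta\in\cB_K$ has $\zeta+\zeta_i\mathbin{\dot\in}\cB_K$ for all $i$.
Put $\eta=\delta^{1/(d+1)}$. By (S3), $\cB_K$ is covered by
$B^C\eta^{-d}$ balls of radius $\eta$. Hence
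\[
 |\cS_K|\le B^C\eta^{-d(d+2)}\eta^{(d+1)^2}=B^C\eta ,
\]
and Lemma~\ref{lem:several} applies.
\end{proof}

\section{Newton iteration}\label{sec:newton}

\begin{proposition}[Opening one mode]\label{prop:open}
Let $(G,X^m)$ be a regular family of order $n\ge1$ with $a_n=0$, and let
$0<\eta<|G|$. For every sufficiently small $a_n>0$ there is a regular
family on a set $G'\subset G$, with $|G\setminus G'|<\eta$, whose limit
differs from $X^\infty$ on $G'$ by less than $\eta$ in $\|\cdot\|_1$.
\end{proposition}
\begin{proof}
\step{1. The initial scales.}
We may assume that $c\le\kappa/2$, with $\kappa$ as in
\eqref{eq:annuli}. By (R5), there are $\alpha>0$ and $m_*\ge m_0$ such
that $\omega^{m_*}$ satisfies both inequalities of (R5) with constant
$4\alpha$. We take $m_*$ so large that increments bounded as in
\eqref{eq:C2}, summed over $m>m_*$, change the left sides of these
inequalities by less than $\alpha$.

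Let $m_1$ be large. For $m_0\le m\le m_1$, the differential of
$\Pi_m\Phi$ at $X^m$ is invertible on the compact set $O_m$, by (R3) and
Lemma~\ref{lem:differential}. The implicit function theorem continues
these finitely many maps to small $a_n>0$. From now on, $X^m$ denotes the
continued maps.

Reality and (R1) persist by local uniqueness, since the first $n$
equations form a closed system. Conditions (R2) and (R3) are strict
inequalities on compact sets. In (R4), the set of bad $(K,q,a_n,\sigma)$
is closed, periodic in $q$ and bounded in $\sigma$. The measure of its
$\sigma$-sections is thus upper semicontinuous, and (R4) persists too. We
take $a_n$ so small that each $X^m$ moves by less than $\min(1,\eta/2)$,
and that $\omega^{m_*}$ satisfies (R5) with constant $3\alpha$. With
these choices, no constant below depends on $m_1$ or $a_n$.

Put $G_{m_1}=G$. Let $m>m_1$, and suppose that the maps $X^j$, $j<m$,
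satisfy (R1)--(R4) for a compact set $G_{m-1}\subset G$. We construct
$G_m$ and $X^m$. Let $M=L_k$ and $M'=L_{k'}$ be the least scales with
\[
 M^c\ge m^{20},\qquad (M')^c\ge2M .
\]
Then $k$ and $k'$ are comparable to $\log m$, so $m_*\le k\le k'<m$.

\step{2. Exclusion of parameters.}
Cover $G_{m-1}$ by cubes $I$ of radius $\rho_k/10$ centred in $G_{m-1}$.
Their number can be taken at most $\rho_k^{-C}=\exp(m^{o(1)})$. On each
cube, replace $\omega^k$ and the entries of $H_{\Lambda_k}(\zeta)$, formed
with $X^k$, by their Taylor polynomials of degree $M$ in $(K,q)$. For
$|q|\le\pi$ and $|\sigma|\le M^2$ the errors are at most $e^{-M}$, and for
$\omega^k$ this holds in $C^2$. By \eqref{eq:C2}, the polynomial frequency
map is bounded in $C^2$ and $\alpha$-transversal on $I$. Denote the
corresponding shifts by $\widetilde A\ell$.

Let $\cB$ be the set of $(K,\zeta)\in I\times[-\pi,\pi]^d\times[-M^2,M^2]$
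at which the polynomial matrix fails \eqref{eq:good} with $\lambda=2$. By
Cramer's rule, it has complexity at most $B=M^C\le m^C$. By (R4) and
Lemma~\ref{lem:stable},
\[
 |\cB_K|\le Ce^{-m^{20}}\qquad(K\in G_{m-1}\cap I).
\]
Remove the $K\in G_{m-1}\cap I$ for which
$\widetilde A\ell\mathbin{\dot\in}\cB_K$ for some
$2^{\sqrt m}\le|\ell|\le L_m$. Remove also those described in
Corollary~\ref{cor:annuli}, with the radii \eqref{eq:annuli}. By
Lemma~\ref{lem:several} and Corollary~\ref{cor:annuli}, the total loss is
at most
\[
 \exp(m^{o(1)})\bigl(2^{-\sqrt m/2}+L_m^{-\kappa/4}
       +L_m^Ce^{-m^{20}/C}\bigr)\le\tfrac12m^{-2}.
\]
Choose a compact subset $G_m$ of what remains, with
$|G_{m-1}\setminus G_m|\le m^{-2}$.

Let $K\in G_m$, and let $X$ be real with $\|X-X^k(K)\|_1\le\tau_k$. For
$|\ell|\le L_m$, its shifts satisfy
$|A\ell-\widetilde A\ell|\le CL_m\tau_k$, which is much smaller than
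$\exp(-3M^{1/4})$. By Lemma~\ref{lem:stable}, if $\zeta+A\ell$ is not
$(k,4)$-good for $X$, then $\zeta+\widetilde A\ell\mathbin{\dot\in}\cB_K$.
Consequently $X$ satisfies hypothesis (b) of Proposition~\ref{prop:msa},
and
\begin{equation}\label{eq:exterior}
 A\ell\text{ is $(k,4)$-good for }X\qquad(2^{\sqrt m}\le|\ell|\le L_m).
\end{equation}

\step{3. The linearized equation.}
Let $K\in G_m$ and $X=X^{m-1}(K)$. Put
\[
 R=2M,\qquad S=2^{\sqrt m+1},\qquad m'=\lceil2\sqrt m\rceil,\qquad
 L'=L_{m'}.
\]
By \eqref{eq:exterior} and \eqref{eq:row}, the sites $\ell\in\Lambda_m$
with $|\ell|>S$ are $R$-controlled for $H_{\Lambda_m}(0)$. For
$T\in\{L',\infty\}$, consider the weight
\[
 \varphi(\ell)=\gamma_m\max\bigl(S,\min(|\ell|,T)\bigr)^{1/2}.
\]
It is allowed in Lemma~\ref{lem:weight} with $\gamma'=\gamma_{m-1}$,
since $S\ge R^6$ and $\gamma_{m-1}-\gamma_m\ge m^{-2}\ge R^{-1/4}$.

Suppose that $J_m(X)(h,\beta)=f$, and put $\Xi=\|e^\varphi h\|$, the
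supremum norm being taken on Fourier coefficients. Restriction to
$\Lambda_{m'}$ gives
\[
 J_{m'}(X)(\Pi_{m'}h,\beta)=\Pi_{m'}f-\Pi_{m'}H(0)(1-\Pi_{m'})h .
\]
Since $\|X-X^{m'}(K)\|_1\le\tau_{m'}$, (R3) implies
$\|J_{m'}(X)^{-1}\|\le2E_{m'}$. Hence
\begin{equation}\label{eq:core}
 \|\Pi_{m'}h\|+|\beta|\le CE_{m'}\bigl(\|f\|+e^{-\sqrt{L'}}\Xi\bigr).
\end{equation}
For $|\ell|\le S$ we use \eqref{eq:core} and $\varphi\le2\sqrt S$. For
$|\ell|>S$ we use Lemma~\ref{lem:weight}, with
\[
 H_{\Lambda_m}(0)h=f-\sum_j\beta_j\Pi_mb_j,\qquad
 \|e^\varphi b_j\|\le L_m^Ce^{2\sqrt S},
\]
and bound $\beta$ by \eqref{eq:core}. Together these give
\[
 \Xi\le\tfrac12\Xi+e^{R+1}\|e^\varphi f\|
   +e^{3\sqrt S}E_{m'}\bigl(\|f\|+e^{-\sqrt{L'}}\Xi\bigr).
\]
Now $e^{3\sqrt S}E_{m'}\le e^{\sqrt{L'}/2}$, so
$\Xi+|\beta|\le e^{\sqrt{L'}}\|e^\varphi f\|$. In particular, the square
matrix $J_m(X)$ is invertible. The choice $T=L'$ gives
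\begin{equation}\label{eq:inverse}
 \|J_m(X)^{-1}\|\le e^{3\sqrt{L'}}\le E_m^{1/10}
\end{equation}
in the supremum norm. The choice $T=\infty$ gives the same bound in
$\|\cdot\|_{\gamma_m}$.

\step{4. The correction.}
Let $O_m$ be formed with $G_m$. By \eqref{eq:frozen}, the bound
\eqref{eq:inverse} holds on $O_m$ up to a factor $2$. By
Lemma~\ref{lem:differential}, the differential of $\Pi_m\Phi$ at
$X^{m-1}$ then has an inverse of norm at most $E_m$ in
$\|\cdot\|_{\gamma_m}$.

The error $\Pi_m\Phi(X^{m-1})$ vanishes on $\Lambda_{m-1}$. Outside
$\Lambda_{m-1}$ only the last two terms of \eqref{eq:Phi} contribute, and
they are bounded in $\|\cdot\|_{\gamma_{m-1}}$. Therefore
\[
 \|\Pi_m\Phi(X^{m-1})\|_{\gamma_m}\le C\exp\bigl(-m^{-2}L_{m-1}^{1/2}\bigr)
 \le\tau_m^2 .
\]
The second differential is at most $L_m^C$ on a ball of fixed radius.
The contraction principle gives a unique solution $X^m$ of
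$\Pi_m\Phi=0$ with $\|X^m-X^{m-1}\|_{\gamma_m}<\tau_m$. It is holomorphic
near $O_m$. Reality and (R1) follow from uniqueness as before. Condition
(R2) holds because $\sum a_j<1$ and $\tau_m<\varrho/m^2$. Condition (R3)
follows from \eqref{eq:frozen} and \eqref{eq:inverse}.

Finally, apply Proposition~\ref{prop:msa} to $X^m(K)$, $K\in G_m$.
Hypothesis (a) follows from (R4) at the index $k'$ and
Lemma~\ref{lem:stable}. Hypothesis (b) was checked in step~2. Since
$c\le\kappa/2$, we obtain (R4), and the induction is complete.

\step{5. Conclusion.}
Set $G'=\bigcap_mG_m$. Then $|G\setminus G'|\le1/m_1$, and (R5) holds by
the choice of $m_*$. The old and the new limit differ by at most
$\eta/2+2\tau_{m_1}$. It remains to take $m_1$ large.
\end{proof}

\section{Successive openings}\label{sec:openings}

\subsection{At the origin}

\begin{lemma}[The initial family]\label{lem:initial}
There are regular families of order $0$, with
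$X^m=(v(K)\sin\theta,\Omega(K))$ and $\mu(G)$ arbitrarily close to $1$.
\end{lemma}
\begin{proof}
By analyticity, $\partial_{\mathbf e}^2\Omega$ and all the determinants
\eqref{eq:harmonics} are nonzero almost everywhere. Take a compact set $G$
on which this is so. Here $U=0$, and (R1), (R2) and (R5) are immediate.

The matrix $J_m$ is block diagonal in the harmonic $p\ge1$. For $p\ge2$
the block is $p^2\Omega(K)^2-\cD(pK)$. Its first term dominates for large
$p$, so the inverses are uniformly bounded on $O_m$ when $m$ is large. For
$p=1$ the block is
\[
 (h,\beta)\longmapsto(\Omega^2-\cD(K))h-i\beta\Omega v,\qquad h_1=0 .
\]
It is invertible because the eigenvalue is algebraically simple and
$v_1=1$. This proves (R3).

The matrix $H(\zeta)$ is also block diagonal, with blocks
$(\sigma+p\Omega)^2-\cD(q+pK)$. The inverse of such a block can be as
large as $\exp(L_m^{1/4})$ only if $|\sigma+p\Omega|\le C$ and the
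determinant has modulus at most $C\exp(-L_m^{1/4})$. The determinant is a
monic polynomial of degree $2r$ in $\sigma$. So the bad set has measure at
most $CL_m\exp(-L_m^{1/4}/(2r))$, and (R4) holds with $c=1/5$.
\end{proof}

\subsection{Duplication of the spare phonon}

Consider a regular family of order $n$ in which all amplitudes are
positive. Write $K=(K',q)$, with $K'=(K_1,\dots,K_n)$, and put
\[
 \widehat G=\{(K',q,q'):(K',q)\in G,\ (K',q')\in G\}.
\]
This set is compact and has positive measure. Define
$\widehat X^m(K',q,q')$, with $n+2$ components, as follows. The first
$n+1$ components are those of $X^m(K',q)$. The last one is the last
component of $X^m(K',q')$, with the angle $\theta_{n+1}$ renamed
$\theta_{n+2}$.

\begin{proposition}[Duplication]\label{prop:duplicate}
For every $0<\eta<|\widehat G|$, the maps $\widehat X^m$, $m$ large, form
a regular family of order $n+1$, with $a_{n+1}=0$, on a set
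$G'\subset\widehat G$ with $|\widehat G\setminus G'|<\eta$.
\end{proposition}
\begin{proof}
Since $a_{n+1}=0$, the function $U$ is unchanged, and the last two
components of \eqref{eq:Phi} are two copies of the old linearized
equation. Thus (R1) and (R2) hold. The new matrix $H_{\Lambda_m}(\zeta)$
is a direct sum of $2L_m+1$ old ones, at translated values of $\zeta$.
Hence (R4) holds for large $m$ with $c/2$ in place of $c$.

\step{1. Transversality.}
Let $g^m$ and $g$ be the extensions of $\omega^m_{n+1}$ and
$\omega^\infty_{n+1}$ described after \eqref{eq:C2}. We omit the argument
$K'$. By (R5), $\partial_{\mathbf e}^2g\ne0$ on $G$. Fubini's theorem on
lines parallel to $\mathbf e$ shows that
\begin{equation}\label{eq:group}
 \partial_{\mathbf e}g(q)\ne\partial_{\mathbf e}g(q')
\end{equation}
almost everywhere on $\widehat G$. Let $G_1\subset\widehat G$ be a compact
set on which \eqref{eq:group} holds, with
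$|\widehat G\setminus G_1|<\eta/2$.

Let $\widehat\omega$ be the new limiting frequency map. Suppose that, at
a point of $G_1$, some $\xi\ne0$ has $\widehat\omega\cdot\xi=0$ and
$s(K,\xi)=0$. The map $K\mapsto\xi K$ is onto $\R^d$, so there is
$w\in\R^d$ with
\[
 \nabla_{K_j}(\widehat\omega\cdot\xi)=\xi_jw\qquad(j\le n+2).
\]
By (R1), the last two of these equations are
\[
 \xi_{n+1}(\nabla g(q)-w)=0,\qquad \xi_{n+2}(\nabla g(q')-w)=0 .
\]
By \eqref{eq:group}, one of $\xi_{n+1},\xi_{n+2}$ vanishes. The remaining
entries of $\xi$ then violate the old transversality at $(K',q)$ or at
$(K',q')$. By compactness, $\widehat\omega$ is transversal on $G_1$ with
some positive constant. The second inequality in (R5) is inherited.

\step{2. The mixed harmonics.}
It remains to prove (R3). Write the new Fourier index as $(\ell,p,p')$,
with $\ell\in\Z^n$. In the notation of Lemma~\ref{lem:differential}, the
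new matrix $J_m$ is the direct sum of $J'$, of $J''$ at $q$, of $J''$ at
$q'$, and of a block on the indices with $pp'\ne0$. The first three
satisfy (R3).

Let $H^\flat(\zeta)$ be the restriction of the old matrix \eqref{eq:H},
formed with $X^m$, to $\Z^n\times\{0\}$. It is a direct summand of that
matrix and depends on the parameters only through $K'$. The fourth block
is the odd part of the direct sum of the matrices
\[
 H^\flat_{[-L_m,L_m]^n}\bigl(\widehat A(0,p,p')\bigr),\qquad
 0<|p|,|p'|\le L_m,
\]
where $\widehat A$ denotes the shifts of $\widehat X^m$.

Let $M=L_k$ be the least scale with $M^c\ge m^{20}$. By the old (R4) and
Lemma~\ref{lem:stable}, for each value of the first component of $\zeta$,
the matrix $H^\flat(\zeta)$ satisfies \eqref{eq:good} on $[-M,M]^n$, with
$\lambda=2$, except on a set of $\sigma$ of measure $e^{-m^{20}}$.

Cover $G_1$ by finitely many cubes on which
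$|\partial_{\mathbf e}g^m(q)-\partial_{\mathbf e}g^m(q')|\ge1/C$ for all
large $m$. Fix $K'$ and $(\ell,p,p')$, and move along a line
\[
 t\longmapsto\bigl(q+t\mathbf e,\ q'-tp\,\mathbf e/p'\bigr).
\]
The first component of $\widehat A(\ell,p,p')$ stays constant. The second
equals $pg^m(q)+p'g^m(q')$ plus a constant, so its derivative is
$p(\partial_{\mathbf e}g^m(q)-\partial_{\mathbf e}g^m(q'))$. By Fubini's
theorem, the set of points of $G_1$ at which $\widehat A(\ell,p,p')$ is
exceptional, for some $|(\ell,p,p')|\le L_m$ with $pp'\ne0$, has measure
at most $L_m^Ce^{-m^{20}}$.

Remove these sets for all $m$ beyond a large new index $m_0$, and let $G'$
be a sufficiently large compact subset of what remains. On $G'$, every
site of the fourth block is $2M$-controlled, by \eqref{eq:row} in $\Z^n$.
Its inverse thus has norm at most $2e^{2M}\le E_m^{1/10}$. By
\eqref{eq:frozen}, (R3) holds on $O_m$.
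\end{proof}

\subsection{Iteration}

For a set $G_n\subset\cO^{n+1}$ and $1\le k\le n$, let
$\Gamma_{k,n}\subset\cO^k$ be the set of points over which the section of
$G_n$ has positive measure. Put $\Gamma_{n+1,n}=G_n$.

\begin{proposition}[Finite-dimensional tori]\label{prop:sequence}
Let $0<\varepsilon<1$. There are positive numbers $a_j$ and $\eta_n$, and
regular families of every order $n\ge0$ with amplitudes $a_1,\dots,a_n$.
Their sets $G_n$ and limits $X_{(n)}=(z_{(n)},\omega_{(n)})$ have the
following properties, and $X_{(0)}$ is as in Lemma~\ref{lem:initial}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $G_n$, the entries of $\omega_{(n)}$ are rationally independent,
and so are $2\pi$ and the coordinates of $K_1,\dots,K_{n+1}$.
\item $G_{n+1}\subset\widehat G_n$, $a_{n+1}\le\eta_n$, and
$\|X_{(n+1)}-\widehat X_{(n)}\|_1\le\eta_n$ on $G_{n+1}$.
\item $\eta_0\le\varepsilon/2$, $\eta_{n+1}\le\eta_n/2$, and
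$|\omega_{(n)}\cdot\ell|\ge4(n+1)^2\eta_n$ on $G_n$ for
$0<|\ell|\le n+1$.
\item Every nonempty fibre of $G_n$ over $\cO^n$ has $\mu$-measure at
least $t_n=1-\varepsilon/2+\varepsilon2^{-n-2}$.
\item $\mu(\Gamma_{k,n}\setminus\Gamma_{k,n+1})\le
\varepsilon2^{-n-3}\mu(G_n)$ for $k\le n+1$.
\end{enumerate}
\end{proposition}
\begin{proof}
In any regular family, (a) holds almost everywhere. Indeed, by
transversality the gradient of $\omega^\infty\cdot\ell$ is nonzero at each
of its zeros in $G$, for every $\ell\ne0$. So Lemma~\ref{lem:initial}
provides $G_0$ satisfying (a) and (d).

Given the family of order $n$, choose $\eta_n$ satisfying (c). This is
possible by (a) and compactness. Apply Proposition~\ref{prop:duplicate},
then Proposition~\ref{prop:open}, and then pass to a compact subset on
which (a) holds. We obtain a family satisfying (a) and (b) on a set
$G'\subset\widehat G_n$, with $\mu(\widehat G_n\setminus G')$ as small as
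we wish.

Let $G_{n+1}$ be the union of those fibres of $G'$ over $G_n$ that have
measure at least $t_{n+1}$. It is compact, because the measure of the
fibres is upper semicontinuous. Let $\Delta\subset G_n$ be the set of
points left with an empty fibre. Every fibre of $\widehat G_n$ over $G_n$
has measure at least $t_n$, so
\[
 \mu(\Delta)\le\frac{\mu(\widehat G_n\setminus G')}{t_n-t_{n+1}} .
\]
For $k=n+1$, the set in (e) is $\Delta$. For $k\le n$, the section of
$G_n$ over a point of $\Gamma_{k,n}\setminus\Gamma_{k,n+1}$ lies in
$\Delta$ up to a null set. The measure of this section is a fixed positive
function on $\Gamma_{k,n}$, and its integral over
$\Gamma_{k,n}\setminus\Gamma_{k,n+1}$ is at most $\mu(\Delta)$. Hence (e)
holds once $\mu(\Delta)$ is small enough.
\end{proof}

\section{The limiting torus}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the families of Proposition~\ref{prop:sequence}; the labels (a)--(e)
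refer to that proposition. Then $\sum_ja_j\le\sum_n\eta_n\le\varepsilon$.

\step{The set of wave vectors.}
Define
\[
 \cK=\{K\in\cO^{\N}:(K_1,\dots,K_{n+1})\in G_n\text{ for all }n\}.
\]
It is a closed subset of the compact set $G_0^{\N}$. By (d) and (e),
\[
 \mu(G_0)\ge1-\frac\varepsilon2,\qquad
 \Bigl(1-\frac\varepsilon2\Bigr)\Bigl(1-\frac\varepsilon8\Bigr)\mu(G_n)
 \le\mu(G_{n+1})\le\mu(G_n).
\]
By compactness, each point of $\bigcap_{n\ge k-1}\Gamma_{k,n}$ extends to
a point of $\cK$. By (e), this intersection has measure at least
$(1-\varepsilon/4)\mu(G_{k-1})\ge(1-\varepsilon)^k$.

\step{Convergence and invariance.}
Fix $K\in\cK$. By (b), the $j$th component of $X_{(n)}$ converges to a
limit $(z_j,\omega_j)$. Induction on $n$ shows that, everywhere on $G_n$,
the $j$th component of $X_{(n)}$ is within $\sum_{i<n}\eta_i$ of
$(v(K_j)\sin\theta_j,\Omega(K_j))$. This gives the two estimates in the
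theorem.

The functions $U_{(n)}=\sum_{j\le n}a_jz_{(n),j}$ converge to $U$ in
$\|\cdot\|_1$, and $\|U_{(n)}\|_1\le\varrho$. Hence
$\cN(U_{(n)})\to\cN(U)$. Each $U_{(n)}$ solves \eqref{eq:hull}, so
\[
 (\omega\cdot\ell)^2\,\widehat U(\ell)+\widehat{\cN(U)}(\ell)=0
\]
for every finitely supported $\ell$. It follows that
$\sum_\ell(1+|\omega\cdot\ell|^2)|\widehat U(\ell)|<\infty$. The series
\[
 u_x(t)=\sum_\ell\widehat U(\ell)\,e^{i\ell\cdot(\theta+Kx-\omega t)}
\]
therefore converges uniformly with two time derivatives. Its sum is almost
periodic and solves \eqref{eq:crystal}. This proves (i).

\step{The embedding.}
The same bound shows that $\theta\mapsto(u(0),\dot u(0))$ is continuous
from $\T^{\N}$ into $\ell^\infty\times\ell^\infty$. By (a), the vectors
$\ell K$ are distinct modulo $2\pi\Z^d$. The mean over $x\in\Z^d$ of
$u_x(0)e^{-iK_j\cdot x}$ is thus $\widehat U(e_j)e^{i\theta_j}$, whose
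first component is $a_je^{i\theta_j}/(2i)$. So the map is injective, and
(ii) follows by compactness.

\step{Rational independence.}
Let $\ell\ne0$ be finitely supported. Choose $n$ such that
$\ell\in\Z^{n+1}$ and $|\ell|\le n+1$. By (b) and (c), we have
$|\omega_j-\omega_{(n),j}|\le2\eta_n$ for $j\le n+1$. Hence
\[
 |\omega\cdot\ell|\ge4(n+1)^2\eta_n-2(n+1)^2\eta_n>0 .
\]
The independence of the wave vectors is part of (a). By Kronecker's
theorem, each orbit is dense in $\T^{\N}$. Its Fourier exponents in time
include every $\omega_j$, so they do not lie in a finitely generated
group. This proves (iii).
\end{proof}

\end{document}
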